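\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\F}{\mathbf{F}_{2}}
\newcommand{\HZ}{H\underline{\Z}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\MUG}{MU^{(\!(G)\!)}}
\newcommand{\BPG}{BP^{(\!(G)\!)}}
\newcommand{\Et}{\mathcal{E}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Sq}{Sq}
\DeclareMathOperator*{\colim}{colim}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Slices and Wilson spaces]{Slices and Wilson Spaces for the Norms of Real Bordism}
\author{Claude}
\date{Autonomous unpublished manuscript}

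\begin{abstract}
For a cyclic $2$-group $G$, we determine the $\HZ$-homology of the $G$-spaces which represent $\MUG$ in regular degrees. It is a wedge of suspensions of $\HZ$ by induced regular representation spheres, and it is polynomial, with one orbit of generators for each slice cell of the spectrum. This gives the mod $2$ homology of all the fixed point spaces, the unstable operations, and an analogue of Wilson's splitting theorem for the quotients $\BPG\langle m\rangle$.
\end{abstract}

\maketitle

\section{Introduction}

The Slice Theorem of Hill, Hopkins and Ravenel \cite{HHR} says that the layers of $\MUG=N_{C_2}^{G}MU_{\mathbf R}$, for $G$ a cyclic $2$-group, are wedges of suspensions of $\HZ$ by induced regular representation spheres. These suspensions are exceptional. The same authors \cite{HHRsusp} and Yarnall \cite{Yarnall} found that other representation suspensions of $\HZ$ have long slice towers full of torsion; see \cite{HY,DWilson,GK} for later work. The homology of a $G$-space is assembled from suspensions of $\HZ$, so one does not expect it to have simple slices. We show that it does for the spaces which represent $\MUG$ itself.

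The classical model is Wilson's thesis. He proved that the even spaces in the $\Omega$-spectrum of $MU$ have torsion free, polynomial homology \cite{WilsonI}, and that in a range the spaces of $BP\langle m\rangle$ split off those of $BP$ \cite{WilsonII}. With the Hopf ring of Ravenel and Wilson \cite{RW}, these facts are the basis for the unstable use of complex bordism. For $G=C_2$, the first was extended to $MU_{\mathbf R}$ by Hill and Hopkins \cite{HH}, and the second by Kitchloo and Wilson \cite{KW}. We know of no earlier result for a larger group.

\begin{defn}
A \emph{slice cell} for $G$ is a spectrum $G_+\wedge_K S^{j\rho_K}$, where $K$ is a nontrivial subgroup and $\rho_K$ is its regular representation. An $\HZ$-module is \emph{pure} if it has the form $\HZ\wedge W$ for $W$ a wedge of slice cells, bounded below and finite in each dimension. A $G$-space $B$ is \emph{pure} if $\HZ\wedge B_+$ is.
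\end{defn}

This is homological purity in the sense of \cite{HillFree}. The slice tower of a pure module splits. Write $\M=\MUG$, and let $X_V$ be the identity component of $\Omega^\infty(S^V\wedge\M)$.

\begin{thm}\label{thm:main}
Let $G=C_{2^n}$ and let $k$ be an integer. List the slice cells of positive dimension in the slices of $S^{k\rho_G}\wedge\M$ as $G_+\wedge_{K_\alpha}S^{j_\alpha\rho_{K_\alpha}}$. Then there are classes $\bar y_\alpha$ in the $K_\alpha$-equivariant homology of $X_{k\rho_G}$, of degree $j_\alpha\rho_{K_\alpha}$, which give an equivalence
\[
\HZ\wedge S^0[G\cdot\bar y_\alpha]\xrightarrow{\ \simeq\ }\HZ\wedge X_{k\rho_G+}.
\]
In particular $X_{k\rho_G}$ is pure, and $H_*(X_{k\rho_G}^G;\F)$ is a polynomial algebra with one generator of degree $j_\alpha$ for each $\alpha$.
\end{thm}

Here $S^0[G\cdot\bar y_\alpha]$ is the twisted monoid ring of \cite[\S2.4]{HHR}, a wedge of slice cells indexed by orbits of monomials. The homotopy groups of $X_{k\rho_G}^G$ are largely unknown for $n\geq2$, and the proof does not compute them.

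Let $\M\langle m\rangle$ be the quotient of $\M$ by the orbits of the generators $\bar r_i$ of \cite{HHR} with $i\notin\{1,3,\dots,2^m-1\}$. It is a form of $\BPG\langle m\rangle$. Put $X_{k\rho_G}\langle m\rangle=\Omega^\infty(S^{k\rho_G}\wedge\M\langle m\rangle)$.

\begin{thm}\label{thm:split}
For $1\leq k\leq 2^{m+1}-2$, the $G$-space $X_{k\rho_G}\langle m\rangle$ is pure, and the map $X_{k\rho_G}\to X_{k\rho_G}\langle m\rangle$ has an equivariant homotopy section. Hence
\[
\M^{k\rho_G}(B)\to\M\langle m\rangle^{k\rho_G}(B)
\]
is onto for every $G$-space $B$.
\end{thm}

For $G=C_2$ the known range includes one more space, $k=2^{m+1}-1$.

There are two steps. We first show that the Ravenel--Wilson indecomposables are a signed permutation module with a basis of norms. This produces the map in Theorem~\ref{thm:main} and shows that it is an underlying equivalence. We then bound the cohomology of the fixed point spaces. That step uses Carrick's theorem that $\M$ is cofree \cite{Carrick} and Lannes' theorem on homotopy fixed points \cite{Lannes}.

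\emph{All spectra are localized at $2$}, and $\Z$ means $\Z_{(2)}$.

\subsection{Names of groups and representations}
Fix a generator $\gamma$ of $G$. The letters $K$ and $L$ denote nontrivial subgroups, and $Z$ is the subgroup of order $2$. We write $K'$ for the subgroup of index $2$ in $K$, which may be trivial, and $\gamma_K=\gamma^{|G/K|}$ for the generator of $K$. This element has degree $(-1)^j$ on $S^{j\rho_K}$. The restriction of $\rho_L$ to $K$ is $|L/K|\rho_K$. Finally, $\PP$ is $\mathbf{CP}^\infty$ with $Z$ acting by conjugation.

\subsection{Norms of Real bordism}
The facts in this subsection and the next are known. Let $R$ be the underlying homotopy of $\M$. The first factor of $\M$ gives a Real orientation $\bar x$, with underlying class $x$ and formal group law $F$. We have $\gamma x=\theta(x)$ for a strict isomorphism $\theta\colon F\to\gamma F$. More generally $\gamma_Kx=\theta_K(x)$, where
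\[
\theta_K=\gamma^{c-1}\theta\circ\dots\circ\gamma\theta\circ\theta,\qquad c=|G/K|.
\]
In particular $\theta_Z(x)=-[-1]_F(x)$.

\begin{prop}[\cite{HHR}]\label{prop:HHR}\leavevmode
\begin{enumerate}
\item The ring $R$ is polynomial on the $\gamma^lr_i$ with $i\geq1$ and $0\leq l<|G|/2$. Here $|r_i|=2i$, $\gamma_Zr_i=(-1)^ir_i$, and $x+\sum r_ix^{i+1}$ is the strict isomorphism from $F$ to the $2$-typification of $\gamma F$.
\item The wedge of the slices of $\M$ is $\HZ\wedge S^0[G\cdot\bar r_1,G\cdot\bar r_2,\dots]$. The same holds for $\M\langle m\rangle$, with only the remaining generators. For both spectra, $\pi^K_{j\rho_K}$ maps isomorphically onto the underlying classes of degree $j|K|$ on which $\gamma_K$ acts by $(-1)^j$.
\item We have $\pi^K_{-1}(S^{j\rho_K}\wedge\HZ)=0$ for all $j$.
\item The ring $\pi_*\Phi^K\HZ$ is polynomial over $\F$ on a class of degree $2$. It injects into the homotopy of the Tate spectrum $H\Z^{t(K/K')}$.
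\end{enumerate}
\end{prop}

\begin{thm}[\cite{Carrick}; \cite{HK} for $G=C_2$]\label{thm:cofree}
The map $\M\to F(EG_+,\M)$ is an equivalence.
\end{thm}

\subsection{The underlying homology}
Let $Q^w$ be the indecomposables in the integral homology of the underlying space $X_{2w}$. The product of $\M$ makes $Q=R\oplus\bigoplus_wQ^w$ a commutative ring. We call $w$ the \emph{weight}, and we give $R_{2i}$ weight $-i$ and degree $0$. Let $b_i\in Q^1$ be the image under $x$ of the standard generator of $H_{2i}\PP$, and put $b(s)=\sum_{i\geq1}b_is^i$.

\begin{thm}[\cite{WilsonI,RW}]\label{thm:RW}
The ring $H_*(X_{2w};\Z)$ is polynomial on classes of even degree. The $b_i$ generate $Q$ as an $R$-algebra, and $b(s+t)=b(s)+_Fb(t)$.
\end{thm}

The cited statements are for $MU$. They carry over because $\M$ is nonequivariantly a free $MU$-module on even generators. By rational homotopy theory, $Q^w$ has the rank of $R_{2(j-w)}$ in degree $2j>0$.

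The group $G$ acts on $Q$ by ring automorphisms, with $\gamma b(s)=\theta(b(s))$. If $w=k|K|/2$, then $X_{2w}$ underlies the $K$-space $X_{k\rho_K}$. The resulting action of $\gamma_K$ on $Q^w$ is $(-1)^k$ times the one just described. \emph{When $Q^w$ is regarded as a $K$-lattice, we mean this geometric action.}

\section{The cast: some special lattices}\label{sec:lattices}

By a lattice we mean a graded representation on free $\Z$-modules, of finite rank in each degree. All our lattices lie in even degrees, and $\gamma_Z$ acts by $(-1)^j$ in degree $2j$. For a group of order $2$ we write $\hat H$ for zeroth Tate cohomology.

\subsection{Pure lattices}
\begin{defn}
An $L$-lattice is \emph{pure} if it is a sum of lattices $\Ind_K^L\tilde H_*(S^{j\rho_K})$. We call $K$ the \emph{stabilizer} of such a summand.

An element $q$ of degree $j|K|$ in a lattice $P$ is \emph{$K$-semi-invariant} if $\gamma_Kq=(-1)^jq$. We let $\Br_K(P)_j$ be the group of these elements, modulo those of the form $q+(-1)^j\gamma_Kq$ with $q$ fixed by $K'$.
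\end{defn}

This is a signed form of the Brauer quotient \cite{Broue}. It is an $\F[L/K]$-module, and $\Br_ZP=P/2$. If $P$ is a single summand with stabilizer $K_1$, then
\[
\Br_KP=\begin{cases}P/2\cong\F[L/K_1]&K\subseteq K_1,\\0&\text{otherwise.}\end{cases}
\]
So a pure lattice is determined by the dimensions of its Brauer quotients. Moreover, for $P$ pure and $K\neq Z$, restriction is an isomorphism
\begin{equation}\label{eq:Br}
\Br_KP\cong\hat H(K/K';\Br_{K'}P),
\end{equation}
which doubles degrees.

The next lemma is familiar for permutation modules \cite{Bouc}.

\begin{lemma}\label{lem:splitting}\leavevmode
\begin{enumerate}
\item Let $f\colon P\to P'$ be a map of pure lattices. If $\Br_Kf$ is injective for every stabilizer $K$ occurring in $P$, then $f$ is split injective with pure cokernel.
\item Let $P_\bullet$ be a nonnegative complex of pure lattices, bounded in each internal degree. If every $\Br_KP_\bullet$ is exact in positive degrees, then $P_\bullet$ is the sum of a contractible complex and a pure lattice in degree $0$.
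\end{enumerate}
\end{lemma}

\begin{proof}
Work in one internal degree. Let $P_1$ be a summand of $P$ with stabilizer $K$. The module $\Br_KP_1=\F[L/K]$ has simple socle, so it injects into $\Br_KP_1'$ for a single summand $P_1'$ of $P'$. This forces $P_1'$ to have stabilizer $K$. Then $P_1\to P_1'$ is an isomorphism mod $2$, hence an isomorphism. Divide $P$ and $P'$ by $P_1$ and repeat. This proves (1). For (2), apply (1) to the top differential and descend.
\end{proof}

\subsection{Recognizing pure lattices}
\begin{lemma}\label{lem:recognition}
Let $K\neq Z$, and let $P$ be a $K$-lattice which is pure over $K'$. For each nontrivial $K_1\subseteq K$, let $\Sigma(K_1)$ be a set of $K_1$-semi-invariant elements. Suppose that $\Sigma(K_1)$ spans $\Br_{K_1}P$ for $K_1\neq K$, and that $\Sigma(K)$ spans $\hat H(K/K';\Br_{K'}P)$. Then $P$ is pure, and
\[
P=\bigoplus_\alpha\Ind_{K_\alpha}^K\Z y_\alpha\qquad\text{for suitable }y_\alpha\in\Sigma(K_\alpha).
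\]
\end{lemma}

\begin{proof}
Choose elements of $\Sigma(K)$ which give a basis of $\hat H(K/K';\Br_{K'}P)$. By Lemma~\ref{lem:splitting}, their span is a summand of $P$ over $K'$, and the quotient $\bar P$ is pure over $K'$. The module $\Br_{K'}\bar P$ has no Tate cohomology, so it is free over $K/K'$.

Let $K_1\subseteq K'$ be the largest stabilizer occurring in $\bar P$. We claim that $\Br_{K_1}\bar P$ is free over $K/K_1$. We have just seen this if $K_1=K'$. Otherwise it is free over the nontrivial subgroup $K'/K_1$, and for a cyclic $2$-group that implies freeness.

Since $\F[K/K_1]$ is local, we can choose a free basis from $\Sigma(K_1)$. This gives a map to $\bar P$ from a sum of lattices $\Ind_{K_1}^K\Z y$, and the map is an isomorphism on $\Br_{K_1}$. By Lemma~\ref{lem:splitting} it splits over $K'$, and its cokernel is pure over $K'$ with smaller stabilizers. Replace $\bar P$ by this cokernel and continue until nothing is left.
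\end{proof}

\section{The indecomposables in the homology of \texorpdfstring{$X_{k\rho}$}{X}}\label{sec:Q}

\subsection{Rings of curves}
We use Cartier's theory of $2$-typical curves \cite[\S16]{Haz}. These form a group, and they are preserved by homomorphisms of formal group laws. The coefficients $\beta_i$ of $s^{2^i}$ in such a curve $\phi(s)$ can be prescribed freely. The coefficient of $s^l$ is then a polynomial without constant term in the $\beta_i$ with $2^i\leq l$.

Thus $(R/2)[\beta_0,\beta_1,\dots]$ carries the universal $2$-typical curve $\phi$ in $F$. Give $\beta_i$ weight $1$ and degree $2^i$, and let $G$ act by $\gamma\phi=\theta\circ\phi$.

\begin{defn}
Let $A_K$ be the largest quotient ring of $(R/2)[\beta_0,\beta_1,\dots]$ on which $K$ acts trivially. Let $R_K$ be the corresponding quotient of $R/2$.
\end{defn}

The ring $R_K$ is polynomial on the $\gamma^lr_i$ with $0\leq l<|G/K|$, and over it $\theta_K$ is an automorphism of $F$. Write $h_i$ for the coefficient of $s^{2^i}$ in $\theta_K\circ\phi-\phi$. Both curves are $2$-typical, so
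\[
A_K=R_K[\beta_0,\beta_1,\dots]/(h_1,h_2,\dots).
\]
These rings are positively graded by twice the degree minus the weight. In particular, a regular sequence of homogeneous elements may be reordered.

\begin{lemma}\label{lem:regular}
The sequence $h_1,h_2,\dots$ is regular. Hence $A_K$ has the same bigraded dimensions as $R_K[\beta_0]$.
\end{lemma}

\begin{proof}
Let $t_i$ be the coefficient of $x^{2^i}$ in $\theta_K$. Consider a point with values in a field. The endomorphism $\pi=\theta_K-_F\mathrm{id}$ and the curve $\phi$ are each zero or have a leading term whose exponent is a power of $2$. The elements $h_1,\dots,h_j$ vanish exactly when $\pi\circ\phi\equiv0$ modulo $s^{2^{j+1}}$. So their zero locus lies in the union of the loci
\begin{equation}\label{eq:loci}
t_1=\dots=t_a=0,\qquad\beta_0=\dots=\beta_{j-a-1}=0,\qquad0\leq a\leq j.
\end{equation}

In the isomorphism from a formal group law to its $2$-typification, the coefficient of $x^{2^i}$ is decomposable. So Proposition~\ref{prop:HHR}(1) gives
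\[
t_i\equiv\sum_{l<|G/K|}\gamma^lr_{2^i-1}
\]
modulo decomposables. The $t_i$ are therefore part of a set of polynomial generators of $R_K$, and each locus \eqref{eq:loci} has codimension $j$. This proves regularity. The last claim holds because $h_i$ has the bidegree of $\beta_i$.
\end{proof}

\subsection{Tate cohomology}
Let $S$ be an $\F$-algebra with an involution $\sigma$. The norm $Nq=q\cdot\sigma q$ is a ring homomorphism $S\to\hat H(S)$.

\begin{lemma}\label{lem:Tate}
If $q,\sigma q$ is a regular sequence in $S$ and $Nq$ is not a zero divisor in $\hat H(S)$, then
\[
\hat H(S)/Nq\longrightarrow\hat H\big(S/(q,\sigma q)\big)
\]
is an isomorphism.
\end{lemma}

\begin{proof}
The Tate cohomology of an $\F[C_2]$-module is the same in all degrees. The long exact sequence for multiplication by $Nq$ gives $\hat H(S/Nq)=\hat H(S)/Nq$. Next, the sequence
\[
0\to S/Nq\to S/q\oplus S/\sigma q\to S/(q,\sigma q)\to0
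\]
is exact and its middle term is induced. So its connecting map is an isomorphism. An invariant $v\in S/Nq$ has an image on the right which lifts to $(v,0)$, and the connecting map sends that image back to $v$.
\end{proof}

\begin{prop}\label{prop:TateA}
For $K\neq Z$, the norm induces an isomorphism from $A_K$ onto the even weight part of $\hat H(K/K';A_{K'})$.
\end{prop}

\begin{proof}
Let $\sigma=\gamma_K$, which permutes the generators of $R_{K'}$ freely. The ring
\[
S=R_{K'}[\beta_0,\beta_1,\beta_1',\beta_2,\beta_2',\dots]
\]
classifies pairs of $2$-typical curves, $\phi$ in $F$ and $\phi'$ in $\sigma F$, with the same linear term. Let $\sigma$ exchange them. For $i\geq1$, let $q_i$ be the coefficient of $s^{2^i}$ in $\theta_K\circ\phi-\phi'$.

The equations $q_i=0$ eliminate the variables $\beta_i'$, and they turn $\sigma q_i$ into the element $h_i$ for $K'$. By Lemma~\ref{lem:regular}, the sequence $q_1,\sigma q_1,q_2,\sigma q_2,\dots$ is regular. Its quotient is $A_{K'}$, compatibly with $\sigma$.

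The group $\hat H(S)$ has the invariant monomials as a basis. The norm factors through the largest quotient of $S$ on which $\sigma$ acts trivially, namely $R_K[\beta_0,\beta_1,\dots]$. It makes $\hat H(S)$ a free module over this ring on $1$ and $\beta_0$. The image of $q_i$ in this ring is the element $h_i$ for $K$, so $Nq_1,Nq_2,\dots$ is regular on $\hat H(S)$. Repeated use of Lemma~\ref{lem:Tate} now gives
\[
\hat H(K/K';A_{K'})=N(A_K)\oplus\beta_0N(A_K),
\]
with $N$ injective on $A_K$. The first summand has even weight and the second has odd weight.
\end{proof}

\subsection{A basis of norms}
A \emph{monomial} in $Q$ is an element $\mu=vb_{i_1}\cdots b_{i_r}$ with $v\in R$ homogeneous and $r\geq1$. For $\mu\in Q$ of weight $k$ and degree $2j$, put
\[
N^K\mu=\prod_{0\leq l<|K|/2}\gamma_K^l\mu,
\]
using the action by ring automorphisms. Under that action $\gamma_Z\mu=(-1)^{j+k}\mu$. So $N^K\mu$ is a $K$-semi-invariant element of $Q^{k|K|/2}$ of degree $j|K|$.

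\begin{thm}\label{thm:Q}
For every $K$ and $k$, the $K$-lattice $Q^{k|K|/2}$ is pure, and its summands are generated by norms $N^{K_\alpha}\mu_\alpha$ of monomials. Moreover $N^K$ induces an isomorphism from the weight $k$ part of $A_K$ to $\Br_KQ^{k|K|/2}$ in positive degrees.
\end{thm}

\begin{proof}
Over $Q/2$, the series $b(s)$ is a homomorphism from the additive law to $F$. It is therefore a $2$-typical curve fixed by $[-1]_F$. This gives an equivariant ring map $A_Z\to Q/2$ which doubles degrees. It is onto by Theorem~\ref{thm:RW}, and Lemma~\ref{lem:regular} shows that the dimensions agree. The monomials span $Q^k$, so they contain a basis. This settles $K=Z$.

Now let $K\neq Z$, and put $P=Q^{k|K|/2}$. By induction $P$ is pure over $K'$, and for $K_1\subseteq K'$ the norms $N^{K_1}\mu$ span $\Br_{K_1}P$. Also $N^{K'}$ identifies $\Br_{K'}P$ with the weight $2k$ part of $A_{K'}$, compatibly with the action of $K/K'$. We have
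\[
N^{K'}(\mu\cdot\gamma_K\mu)=N^K\mu.
\]
So Proposition~\ref{prop:TateA} shows that $N^K$ identifies $\hat H(K/K';\Br_{K'}P)$ with the weight $k$ part of $A_K$. Apply Lemma~\ref{lem:recognition}, and then \eqref{eq:Br}.
\end{proof}

\begin{cor}\label{cor:abstract}
The $G$-lattice $Q^{k|G|/2}$ is isomorphic to the underlying homotopy of $S^{k\rho_G}\wedge\M$ in positive degrees.
\end{cor}

\begin{proof}
Both lattices are pure. For each of them, $\Br_K$ in degree $j$ has the dimension of $R_K$ in weight $k|G/K|-j$. For the first this is Theorem~\ref{thm:Q} and Lemma~\ref{lem:regular}. For the second it is a count of the monomials in the $\gamma^lr_i$ which $K$ fixes up to sign.
\end{proof}

\section{Borel cohomology computations}\label{sec:Borel}

In this section $C$ is a group of order $2$, cohomology has coefficients in $\F$, and $H^*BC=\F[a]$. For a $C$-space $B$, let $\bar H(B)$ be the Borel cohomology $H_C^*(B)$ modulo $a$-power torsion.

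\subsection{Types of classes}
We use Steenrod operations to recover a grading on $\bar H(B)$. The idea comes from the Smith theory of Dwyer and Wilkerson \cite{DW} and from the use of Singer's functor by Lannes and Zarati \cite{LZ}.

Put $\xi_0=1+t$ and $\xi_i=a^{1-2^i}(t^{2^{i-1}}+t^{2^i})$ for $i\geq1$. For $v\in\bar H(B)$ of degree $D$, use the Milnor basis to define
\[
\psi(v)=\sum_{i_1,i_2,\dots}\xi_0^{D-i_1-i_2-\cdots}\,\xi_1^{i_1}\xi_2^{i_2}\cdots\,\Sq(i_1,i_2,\dots)v\ \in\ \bar H(B)[a^{-1}][[t]].
\]
By \cite{Milnor} this is a natural ring homomorphism, with $\psi(y)=\sum\xi_iy^{2^i}$ for $y$ of degree $1$. If $w=y(y+a)$, then
\[
\psi(y)=y+g,\qquad g=\sum_{i\geq0}t^{2^i}a^{1-2^{i+1}}w^{2^i},\qquad g^2+ag=tw.
\]
It follows that $\psi(a)=a$ and $\psi(w)=(1+t)w$. In particular $\psi$ extends to $\bar H(B)[a^{-1}]$.

\begin{defn}
A class $v$ has \emph{type $d$} if $\psi(v)=(1+t)^dv$.
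\end{defn}

Nonzero classes of different types are linearly independent. If $C$ acts trivially on $B$ and $v\in H^d(B)$, put $\St(v)=\sum_ia^{d-i}\Sq^iv$.

\begin{lemma}\label{lem:St}
Let $C$ act trivially on $B$. The classes of type $d$ and degree $2d$ in $\F[a]\otimes H^*B$ are exactly the $\St(v)$ with $v\in H^d(B)$. Moreover
\begin{equation}\label{eq:SqSt}
\Sq\,\St(v)=\sum_i(1+a)^{d-i}\St(\Sq^iv).
\end{equation}
\end{lemma}

\begin{proof}
For a product $v=y_1\cdots y_d$ of classes of degree $1$, we have $\St(v)=w_1\cdots w_d$. This has type $d$, and \eqref{eq:SqSt} holds because $\Sq w=w(1+a+w)$. An identity among Steenrod operations which holds on such products holds on all classes of degree $d$.

Conversely, take a nonzero class of type $d$, and let its term of lowest degree in $H^*B$ be $a^lv$, with $v\in H^i(B)$. The map $\psi$ multiplies this term by $(1+t)^i$, modulo higher terms. So $i=d$, and $l=d$ if the total degree is $2d$. Subtracting $\St(v)$ leaves a class of type $d$ with no term in $H^i(B)$ for $i\leq d$. Such a class is zero.
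\end{proof}

\subsection{Homotopy fixed points}
Restriction gives a map $H_C^*(B)\to\F[a]\otimes H^*(B^{hC})$. We say that $B$ has \emph{enough Borel classes} if the coefficients of the powers of $a$ in its image span $H^*(B^{hC})$.

Suppose that $B$ is connected and has finitely many nonzero homotopy groups, all finite $2$-groups. Lannes' theorem \cite[\S\S3.4, 4.3]{Lannes}, \cite{Morel} says that
\[
\mathrm{Fix}\,H_C^*(B)\cong H^*(B^{hC}),
\]
where $\mathrm{Fix}$ is left adjoint to $\F[a]\otimes-$ on unstable modules. The span of the coefficients is an unstable submodule through which the unit of this adjunction factors. So it is everything, and $B$ has enough Borel classes.

\begin{lemma}\label{lem:enough}
Let $\Et$ be a connected spectrum with $C$-action, and put $B=\Omega^\infty\Et$. Suppose that $B^{hC}$ is connected, and that the homotopy groups of $\Et$ and $\Et^{hC}$ are finitely generated. Then $B$ has enough Borel classes.
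\end{lemma}

\begin{proof}
Lannes' theorem applies to $B_s=\Omega^\infty\tau_{\leq s}(\Et/2^s)$. The map of towers
\[
\{\Et^{hC}/2^s\}\longrightarrow\{(\tau_{\leq s}(\Et/2^s))^{hC}\}
\]
is an equivalence on limits, and all homotopy groups in both towers are finite. So it is a pro-isomorphism on each homotopy group. Therefore
\[
\colim_sH^*(B_s^{hC})\cong\colim_sH^*\big(\Omega^\infty(\Et^{hC}/2^s)\big)\cong H^*(B^{hC}).
\]
Every class on $B^{hC}$ thus comes from some $B_s^{hC}$, where it is a sum of coefficients of Borel classes. These Borel classes pull back to $B$.
\end{proof}

\subsection{A bound for the fixed points}
A \emph{model} is one of the $C$-spaces $\PP^r$ or $(\mathbf{RP}^\infty)^r\times(\mathbf{RP}^\infty)^r$, with $C$ exchanging the two factors in the second case. The fixed points of a model $Y$ are $(\mathbf{RP}^\infty)^r$. Restriction to them identifies
\[
\bar H(Y)=\F[a,w_1,\dots,w_r]\subset\F[a,y_1,\dots,y_r],\qquad w_i=y_i(y_i+a).
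\]
This is the standard computation for $BO(2)$ in the first case, and for the quadratic construction in the second.

\begin{prop}\label{prop:bound}
Let $B$ have enough Borel classes. Suppose that $\bar H(B)$ has a basis over $\F[a]$ with $\nu_d<\infty$ elements in degree $2d$ and none in odd degrees. Suppose also that each coordinate function $\bar H(B)\to\F[a]$ factors $\F[a]$-linearly through the map induced by some $C$-map $Y\to B$ from a model. Then
\[
\dim H^d(B^{hC})\leq\nu_d.
\]
\end{prop}

\begin{proof}
The hypothesis has two consequences for a class in $\bar H(B)[a^{-1}]$. It is zero if all its pullbacks to models are zero. It lies in $a^l\bar H(B)$ if all its pullbacks lie in $a^l\bar H(Y)$.

Let $\psi_i$ be the coefficient of $t^i$ in $\psi$. On a model, $\psi_i$ multiplies $a^lp(w)$ by $\binom di$ when $p$ is homogeneous of degree $d$. The functions $d\mapsto\binom di$ span all $\F$-valued functions on $\{0,\dots,D\}$. So for $v\in\bar H(B)$ of degree $D$, suitable sums of the $\psi_iv$ give a decomposition $v=\sum v_d$ with the following property: on every model, $v_d$ pulls back to $a^{D-2d}p(w)$ with $p$ homogeneous of degree $d$. Hence $v_d$ has type $d$ and lies in $a^{D-2d}\bar H(B)$, and it is zero if $2d>D$.

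Let $N_d\subset\bar H(B)$ consist of the classes of type $d$ and degree $2d$. We have shown that
\[
\bar H(B)=\F[a]\otimes\bigoplus_dN_d,
\]
so $\dim N_d=\nu_d$. By Lemma~\ref{lem:St}, each $v\in N_d$ restricts to $\St(v')$ for some $v'\in H^d(B^{hC})$. Let $N_d'$ be the space of all these $v'$.

By \eqref{eq:SqSt}, the component of $\Sq^{2i}v$ of type $d+i$ restricts to $\St(\Sq^iv')$. So $\Sq^iN_d'\subseteq N'_{d+i}$. All coefficients of restricted classes therefore lie in $\bigoplus N_d'$, and this must be all of $H^*(B^{hC})$.
\end{proof}

\section{The slices of \texorpdfstring{$\HZ\wedge X_{k\rho+}$}{HZ smash X}}\label{sec:main}

It costs nothing to work with any nontrivial subgroup $L$, and we will need to in \S\ref{sec:trunc}. Let $X$ be the $L$-space $X_{k\rho_L}$, that is, $\Omega^\infty$ of the connected cover of $S^{k\rho_L}\wedge\M$.

\subsection{Test classes}
For $K\subseteq L$, a \emph{test space} is a $K$-space $Y=\Map_Z(K,\PP^r)$. Its fixed points $Y^{K'}$ form a model for $K/K'$. A \emph{test class} is an element of $\pi^K_{j\rho_K}(\HZ\wedge X_+)$ which is pushed forward along a $K$-map from a test space.

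Since $X$ is an equivariant infinite loop space, $\HZ\wedge X_+$ is a commutative ring with norms. Test spaces are closed under products, coinduction, and restriction to nontrivial subgroups. So test classes are closed under products, norms, these restrictions, and translation by $L$.

\begin{lemma}\label{lem:test}
Let $\mu$ be a monomial of weight $k|L/K|$ and degree $2j$. Then there is a test class in $\pi^K_{j\rho_K}(\HZ\wedge X_+)$ whose underlying indecomposable is $\pm N^K\mu$.
\end{lemma}

\begin{proof}
Write $\mu=vb_{i_1}\cdots b_{i_r}$, and put $k'=k|L/K|$. By Proposition~\ref{prop:HHR}(2), $v$ has a $Z$-equivariant lift $\bar v$. Take the norm of the $Z$-map
\[
\bar v\bar x_1\cdots\bar x_r\colon\PP^{\wedge r}\to S^{k'\rho_Z}\wedge\M,
\]
and compose with $N_Z^K\M\to\M$. The result is a based $K$-map $\Map_Z(K,\PP^r)\to X$.

The cells of $\PP$ give classes $\bar e_i\in\pi^Z_{i\rho_Z}(\HZ\wedge\PP_+)$ lifting the standard generators. Push forward the external norm of $\bar e_{i_1}\times\dots\times\bar e_{i_r}$. On underlying spaces our map is the product of the conjugates of $vx_1\cdots x_r$, one on each factor. So the underlying indecomposable is the product of the conjugates of $\mu$.
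\end{proof}

\begin{lemma}\label{lem:Xcofree}
For $K\subseteq L$ and $C=K/K'$, the map $X^K\to(X^{K'})^{hC}$ is an equivalence, and $X^{K'}$ has enough Borel classes.
\end{lemma}

\begin{proof}
Put $T=S^{k\rho_L}\wedge\M$ and $\Et=\tau_{\geq1}(T^{K'})$. By Theorem~\ref{thm:cofree} there is a fiber sequence
\[
\Et^{hC}\to T^K\to(\tau_{\leq0}T^{K'})^{hC}.
\]
The right hand term has no positive homotopy. The restriction $\pi_0^KT\to\pi_0^{K'}T$ is injective by Proposition~\ref{prop:HHR}(2). So $\Omega^\infty\Et^{hC}=X^K$. By the slice spectral sequence, $T^K$ and $T^{K'}$ are bounded below with finitely generated homotopy groups. Lemma~\ref{lem:enough} therefore applies.
\end{proof}

\subsection{The split slice tower}
Lift the generators $N^{K_\alpha}\mu_\alpha$ of Theorem~\ref{thm:Q} to test classes $\bar y_\alpha$. Put $W=S^0[L\cdot\bar y_\alpha]$. The method of twisted monoid rings gives a map of algebras
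\[
f\colon\HZ\wedge W\to\HZ\wedge X_+.
\]

\begin{thm}\label{thm:equiv}
The map $f$ is an equivalence of $L$-spectra.
\end{thm}

\begin{proof}
The underlying homology of $X$ is polynomial, and the translates of the $\bar y_\alpha$ give a basis of its indecomposables. So $f$ is an underlying equivalence. Assume that it is a $K'$-equivalence. We must show that $\Phi^Kf$ is an equivalence. Put $C=K/K'$.

As a $K$-spectrum, $W$ is a wedge of cells induced from proper subgroups and of spheres $S^{d\rho_K}$. Let $\nu_d$ be the number of the latter. Each of them maps by a product of norms of restrictions of translates of the $\bar y_\alpha$, and so by a test class.

Apply $\Phi^{K'}$ to $f$, and change base along the truncation $\Phi^{K'}\HZ\to H\F$. When $K'$ is trivial, use reduction mod $2$. We obtain an equivalence of $H\F$-modules with $C$-action
\[
H\F\wedge\Phi^{K'}W\simeq H\F\wedge X^{K'}_+.
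\]
Here $\Phi^{K'}W$ is a wedge of free cells and of $\nu_d$ copies of $S^{d\rho_C}$ for each $d$. So $\bar H(X^{K'})$ is free over $\F[a]$, with $\nu_d$ generators in degree $2d$. Each coordinate function is evaluation on a test class, so it factors through a model. Lemma~\ref{lem:Xcofree} and Proposition~\ref{prop:bound} give
\begin{equation}\label{eq:upper}
\dim H_d(X^K;\F)\leq\nu_d.
\end{equation}

Now consider the square
\[
\begin{array}{ccc}
\Phi^K(\HZ\wedge W)&\longrightarrow&\Phi^K(\HZ\wedge X_+)\\[2pt]
\big\downarrow&&\big\downarrow\\[2pt]
\big((\HZ\wedge W)^{K'}\big)^{tC}&\longrightarrow&\big((\HZ\wedge X_+)^{K'}\big)^{tC}.
\end{array}
\]
The bottom map is an equivalence. The left map is injective on homotopy, as one sees by projecting to the wedge summands and using Proposition~\ref{prop:HHR}(4). So $\Phi^Kf$ is injective on homotopy.

The spectrum $\Phi^K\HZ$ is a wedge of suspensions of $H\F$. The target of $\Phi^Kf$ therefore has homotopy $\pi_*\Phi^K\HZ\otimes H_*(X^K;\F)$. By \eqref{eq:upper}, this is in each degree no larger than the homotopy of the source. Hence $\Phi^Kf$ is an equivalence.
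\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $L=G$. Corollary~\ref{cor:abstract} matches the classes $\bar y_\alpha$ with the slice cells. The geometric fixed points of $W$ are the smash product of the free associative rings on the spheres $S^{j_\alpha}$. Applying $\Phi^G$ to $f$ and changing base to $H\F$ gives the last statement.
\end{proof}

\subsection{Fixed points and operations}
\begin{cor}\label{cor:halving}
For a pure $\HZ$-module $\mathcal P$ there are natural isomorphisms
\[
\pi_j\big(H\F\wedge_{\Phi^K\HZ}\Phi^K\mathcal P\big)\cong\Br_K(\pi_*^e\mathcal P)_j.
\]
In particular $H_j(X^K;\F)\cong\Br_K(H_*X)_j$.
\end{cor}

\begin{proof}
Both sides receive natural maps from $\pi^K_{j\rho_K}\mathcal P$. On a summand $S^{j\rho_K}\wedge\HZ$, both maps are the reduction $\Z\to\F$. On all other summands both targets vanish.
\end{proof}

The last isomorphism passes to filtered colimits. So it also gives the mod $2$ homology of $\Omega_0^\infty(D^{-1}\M)^K$ for any $D\in\pi^G_{l\rho_G}\M$. This includes the spectrum used in \cite{HHR} to detect the Kervaire classes.

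\begin{cor}\label{cor:free}
Let $B$ be a $G$-space with $\HZ\wedge B_+\simeq\HZ\wedge W$ pure. Then $\M\wedge B_+\simeq\M\wedge W$ as $\M$-modules. In particular, the unstable operations $\M^{l\rho_G}(X_{k\rho_G})$ map isomorphically onto the $G$-invariant underlying operations.
\end{cor}

\begin{proof}
We lift each cell of $W$ through the slice tower of $\M$ smashed with $B_+$. The layers of that tower are pure, and their connectivity tends to infinity. The obstructions lie in groups $\pi^K_{j\rho_K-1}$ of pure modules, which vanish by Proposition~\ref{prop:HHR}(3).

We get a map $\M\wedge W\to\M\wedge B_+$ which becomes an equivalence after base change to $\HZ$. Its cofiber is bounded below, and $\M\to\HZ$ is an isomorphism on $\underline\pi_0$. So the cofiber is contractible. The last claim follows cell by cell from Proposition~\ref{prop:HHR}(2).
\end{proof}

\section{The slices of \texorpdfstring{$\HZ\wedge X_{k\rho}\langle m\rangle_+$}{HZ smash X<m>}}\label{sec:trunc}

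We resolve $\M\langle m\rangle$ by free $\M$-modules and apply the results above to each term. The range in Theorem~\ref{thm:split} comes from one Koszul complex. Fix $m\geq1$ and a subgroup $K$, and put $c=|G/K|$. Let $\bar R$ be the quotient of $R_K$ by the generators $\gamma^lr_i$ with $i\notin\{1,3,\dots,2^m-1\}$. It is polynomial on $cm$ generators. Let $J$ be its augmentation ideal.

\begin{lemma}\label{lem:Koszul}
The Koszul complex of $h_1,h_2,\dots$ on $\bar R[\beta_0,\beta_1,\dots]$ is exact in positive homological degrees in all weights at most $c(2^{m+1}-2)$.
\end{lemma}

\begin{proof}
We first show that $t_1,\dots,t_{cm}$ vanish together only at the origin of $\operatorname{Spec}\bar R$. Take a field-valued point at which they vanish, and work modulo terms of degree $2^{cm+1}$. Then $\theta_K\equiv x$. Since $[-1]_F$ is a power of $\theta_K$, we have $[2]_F\equiv0$. So all the laws $\gamma^lF$ have height greater than $cm$, and their $2$-typifications are congruent to the additive law.

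By Proposition~\ref{prop:HHR}(1), the additive polynomial
\[
p_l(x)=x+\sum_{i=1}^m\gamma^lr_{2^i-1}\,x^{2^i}
\]
is an isomorphism from $\gamma^lF$ to one of these $2$-typifications. So each $\gamma^lF$ is itself congruent to the additive law, and its isomorphism to its $2$-typification is congruent to $x$. Thus $\gamma^l\theta\equiv p_l$, and $p_{c-1}\circ\dots\circ p_0\equiv x$. This composite has degree at most $2^{cm}$, so it equals $x$. Then every $p_l$ equals $x$, and the point is the origin.

It follows that $t_1,\dots,t_{cm}$ is a system of parameters of $\bar R$. Away from the origin, each locus \eqref{eq:loci} is therefore empty or of codimension $j$. So the Koszul homology $H_q$ is $J$-power torsion for $q\geq1$.

Consequently $H_q$ is also the $q$th homology of the derived $J$-power torsion of the Koszul complex. The local cohomology of $\bar R$ is concentrated in degree $cm$, so $H_q$ is a subquotient of
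\[
H_J^{cm}(\bar R)[\beta_0,\beta_1,\dots]\otimes\Lambda^{q+cm}.
\]
Here $\Lambda$ is the exterior algebra on the Koszul generators, each of weight $1$. The group $H_J^{cm}(\bar R)$ lies in weights at least $c\sum_{i=1}^m(2^i-1)=c(2^{m+1}-2-m)$. So $H_q$ lies in weights at least $c(2^{m+1}-2)+q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:split}]
Let $U$ be the twisted monoid ring on the generators which are killed in $\M\langle m\rangle=\M\wedge_US^0$. The bar construction gives a simplicial $G$-space
\[
X_q=\Omega^\infty(S^{k\rho_G}\wedge\M\wedge U^{\wedge q}).
\]
All the spectra here are connected, so its realization is $X_{k\rho_G}\langle m\rangle$.

Each $X_q$ is a weak product of coinduced spaces $\Map_L(G,X_{i\rho_L})$. By Theorem~\ref{thm:equiv}, $\HZ\wedge X_{q+}$ is $\HZ$ smashed with a twisted monoid ring. In particular $X_q$ is pure, its indecomposables $Q_q$ form a pure lattice, and $H_*X_q\cong\Sym Q_q$ as an algebra with $G$-action.

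The lattice $Q_q$ has one summand $Q^w$ for each monomial in $U^{\wedge q}$. Only the monomials fixed by $K$ contribute to $\Br_K$, and these are norms. Let $S\subset R_K$ be the polynomial ring on the killed generators. Since $N^K$ is multiplicative, Theorem~\ref{thm:Q} identifies $\Br_KQ_\bullet$ with the weight $kc$ part of the bar construction $A_K\otimes S^{\otimes\bullet}$. Its homology is $\operatorname{Tor}^S(A_K,\F)$. By Lemma~\ref{lem:regular}, this is the Koszul homology of Lemma~\ref{lem:Koszul}. So it vanishes in positive degrees when $k\leq2^{m+1}-2$.

The normalized complex of $Q_\bullet$ uses the monomials which are nontrivial in each factor of $U^{\wedge q}$. It is therefore pure, and bounded in each internal degree. By Lemma~\ref{lem:splitting}(2) and the Dold--Kan correspondence, there is a pure summand $Q'\subset Q_0$ for which $Q'\to Q_\bullet$ is an equivariant simplicial homotopy equivalence.

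Since $X_0$ is pure and $H_*X_0\to Q_0$ splits, we can lift the semi-invariant generators of $Q'$ to equivariant homology classes of $X_0$. They give a twisted monoid ring $W'$ and a map
\[
f'\colon\HZ\wedge W'\to\HZ\wedge X_{0+}\to|\HZ\wedge X_{\bullet+}|.
\]
On underlying homology we have a map $\Sym Q'\to H_*X_\bullet$. Filter both sides by powers of the augmentation ideal. These filtrations are finite in each degree, and they split equivariantly in each simplicial degree. The associated graded map $\Sym Q'\to\Sym Q_\bullet$ is a simplicial homotopy equivalence. So our map is a quasi-isomorphism after applying any $\Br_K$.

By Corollary~\ref{cor:halving} and the spectral sequence of a realization, each $\Phi^Kf'$ becomes an equivalence after base change to $H\F$. The modules are bounded below, so $\Phi^Kf'$ is an equivalence. The case of $\Br_Z$ shows that the underlying map is a mod $2$ equivalence of spectra of finite type, hence an equivalence. Thus $f'$ is an equivalence, and $X_{k\rho_G}\langle m\rangle$ is pure.

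By Corollary~\ref{cor:free}, the map
\[
\M^{k\rho_G}\big(X_{k\rho_G}\langle m\rangle\big)\to\M\langle m\rangle^{k\rho_G}\big(X_{k\rho_G}\langle m\rangle\big)
\]
is a product of maps $\pi^K_{j\rho_K}\M\to\pi^K_{j\rho_K}\M\langle m\rangle$. These are onto by Proposition~\ref{prop:HHR}(2), since $R$ surjects onto the underlying homotopy of $\M\langle m\rangle$ with an equivariant splitting. A lift of the fundamental class is the required section.
\end{proof}

We end with some numbers. Let $p_c(j)$ be the coefficient of $z^j$ in $\prod_{i\geq1}(1-z^i)^{-c}$, taken to be zero when $j$ is not an integer. Count the monomials in $R$ according to their stabilizers. Theorem~\ref{thm:main} then says that $H_*(\Omega_0^\infty\M^G;\F)$ has
\[
p_1(j)+\sum_{c=2,4,\dots,2^{n-1}}\frac{p_c(j)-p_{c/2}(j/2)}{c}
\]
polynomial generators in degree $j$. Table~\ref{tab:generators} lists the first few values.

\begin{table}[ht]
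\caption{Numbers of polynomial generators of $H_*(\Omega_0^\infty\M^G;\F)$.}\label{tab:generators}
\begin{tabular}{|c||c|c|c|c|c|c|}
\hline
$j$&1&2&3&4&5&6\\
\hline\hline
$C_2$&1&2&3&5&7&11\\
\hline
$C_4$&2&4&8&14&25&42\\
\hline
$C_8$&3&7&18&39&88&183\\
\hline
\end{tabular}
\end{table}

\end{document}
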